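\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OL}{{\rm O}^{+}(L)}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FG}{\mathcal{F}(\Gamma)}
\newcommand{\FGbb}{\mathcal{F}(\Gamma)^{bb}}
\newcommand{\Yt}{\tilde{Y}}
\newcommand{\Yo}{Y^{\circ}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}

\begin{document}

\title[Exceptional locus of orthogonal modular varieties]{A uniform bound for the exceptional locus of orthogonal modular varieties}
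\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on an orthogonal modular variety defined by a neat group,
all entire curves and all subvarieties not of general type lie in an algebraic subset
whose dimension is bounded by an absolute constant.
Moreover, every subvariety of dimension $\geq 13$ is of general type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The \textit{exceptional locus} of a projective variety is the Zariski closure of the union of
its entire curves and its subvarieties that are not of general type.
(Subvarieties are always irreducible and of positive dimension, and entire curves are nonconstant.)
Green, Griffiths \cite{GG} and Lang \cite{La} conjectured that this locus is a proper subset when the variety is of general type.
In this article we show that for orthogonal modular varieties with neat group,
the dimension of the exceptional locus stays bounded, however large the dimension of the variety is.

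Throughout, $L$ is an integral lattice of signature $(2, n)$, $n\geq 3$, with Hermitian symmetric domain ${\D}$,
and ${\G}$ is a neat subgroup of finite index in the group ${\OL}$ of isometries of $L$ preserving ${\D}$.
We write ${\FG}={\G}\backslash {\D}$, and ${\FGbb}$ for its Baily-Borel compactification.

Our starting point is the work of Ma \cite{Ma2}.
He proved that a subvariety $Y\subset {\FG}$ is of general type if it is \textit{nondegenerate}
for the natural quadratic form on $T{\D}$ and some cusp form of slope $<\dim (Y)$ does not vanish on it.
For $n\geq 22$ he deduced that the nondegenerate subvarieties of non-general type and of dimension
$>k(n)=4[(n-2)/8]+12$ are not Zariski dense.
Our main result has no condition on the tangent spaces or on the dimension of the subvarieties,
covers entire curves, and bounds the size of the locus.

\begin{theorem}[\S \ref{ssec: proof main}]\label{thm: main}
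There is an absolute constant $d_0$ with the following property.
For every $L$ and every neat ${\G}$, there is an algebraic subset $Z\subset {\FGbb}$ with $\dim (Z)\leq d_0$ containing
\begin{itemize}
\item every subvariety of ${\FGbb}$ that is not of general type, and
\item the image of every nonconstant holomorphic map ${\C}\to {\FGbb}$.
\end{itemize}
\end{theorem}

\begin{corollary}
Every subvariety of ${\FG}$ of dimension $>d_0$ is of general type,
and its smooth projective models satisfy the Green-Griffiths-Lang conjecture.
This applies to ${\FG}$ itself when $n>d_0$.
\end{corollary}

For the birational type of individual subvarieties we have an explicit bound, with no exceptional set.

\begin{theorem}[\S \ref{ssec: 13}]\label{thm: 13}
For every $L$ and every neat ${\G}$, all subvarieties of ${\FG}$ of dimension $\geq 13$ are of general type.
\end{theorem}

Since $k(n)\geq 20$ for $n\geq 22$, the algebraic subset in \cite{Ma2} Theorem 1.2 can therefore be taken to be empty.

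Theorem \ref{thm: main} comes from the existence of cusp forms of arbitrarily low slope on \textit{every} subvariety of large dimension.
Let ${\LL}$ be the line bundle of modular forms of weight $1$ on ${\FGbb}$.
By a \textit{model} of a subvariety $Y\subset {\FG}$ we mean a projective resolution ${\Yt}$ of its closure in ${\FGbb}$
such that the reduced inverse image $\Delta$ of the boundary is a simple normal crossing divisor.

\begin{theorem}[\S \ref{ssec: dilation}]\label{thm: slope}
For every rational number $c\geq 1$ there is a constant $d(c)\geq 1$, independent of $n$, $L$ and the neat group ${\G}$,
such that ${\LL}-c\Delta$ is big on every model of every subvariety of ${\FG}$ of dimension $>d(c)$.
\end{theorem}

The constant $d_0=d(3)$ is effective, but it comes from Ramsey's theorem and is very large.
We do not know the best constants in Theorems \ref{thm: main} and \ref{thm: 13}.
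They are at least $3$ and $4$ respectively:
the Siegel modular threefold of level $3$ is a neat orthogonal modular variety,
and it is birational to the Burkhardt quartic, which is rational.
We do not treat groups with torsion (see Remark \ref{rmk: limits}).

Let us compare these results with earlier work.
For the Kodaira dimension of ${\FG}$ itself we refer to \cite{GHS}, \cite{Ma1}.
Nadel \cite{Na}, Rousseau \cite{Ro} and Brunebarbe \cite{Br} proved hyperbolicity properties of locally symmetric varieties
after passing to a sufficiently small subgroup of ${\G}$.
Cadorel \cite{Ca} gave a criterion for a given neat group, which again asks for a cusp form of low slope on the ambient variety.
Lemmas \ref{lem: curvature} and \ref{lem: log canonical} below are his method applied to our domain;
they already remove the nondegeneracy condition from the neat case of the criterion of \cite{Ma2}.
For ball quotients, Bakker and Tsimerman \cite{BT} replaced cusp forms by the geometry of disjoint horoballs.
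This gives the analogue of Theorem \ref{thm: 13} in that setting (\cite{Ca}); see \cite{Me}, \cite{MY} for further results on ball quotients.
Our \S \ref{sec: height} is a rank $2$ version of their idea.
Disjoint cusp neighborhoods yield only a fixed slope, about $4\pi$ in our case,
whereas curves require slope $<1$.
The passage from there to Theorem \ref{thm: slope} is the new part of this article.

\subsection{Outline of the proof}

We attach to each cusp a height function on ${\D}$, and let $H$ be the maximum of these heights.
In \S \ref{sec: height} we modify the Hodge metric, only in the region $H\geq 1$,
into a semipositive singular metric on ${\LL}-\Delta/13$.
An inequality for volumes of divisors (Lemma \ref{lem: dilation}) then reduces Theorem \ref{thm: slope} to the following estimate,
where $\theta$ is the curvature form of ${\LL}$.

\begin{theorem}[\S \ref{ssec: proof volume}]\label{thm: volume}
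For every $\delta>0$ there is a constant $p(\delta)$, independent of $n$, $L$ and the neat group ${\G}$, such that
every subvariety $Y\subset{\FG}$ of dimension $p\geq p(\delta)$ satisfies
\begin{equation*}
\int_{Y\cap \{ H\geq 1\} }\theta^{p} \: \leq \: \delta^{p}\int_{Y}\theta^{p}.
\end{equation*}
\end{theorem}

The logarithm of a single height is strongly superharmonic on $Y$ when $p$ is large.
As with the height functions of Eskin-Margulis-Mozes \cite{EMM}, one wants to keep this property after taking the maximum.
The difficulty is that the number of cusps competing for the maximum at a point may grow with $n$, and $n$ is unrelated to $p$.
We use the fact that the squares of the pairings between cusps are integers.
Together with Ramsey's theorem, this lets us replace the competing cusps by averages of them,
of which only boundedly many essentially different ones compete (Proposition \ref{prop: Ramsey}).
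Ramsey's theorem is used in a related way, to find large regular simplices, in the theory of spherical codes (\cite{BDKS}).

In \S \ref{sec: metric} we collect properties of the Hodge metric.
In \S \ref{sec: height} we study the heights and prove Theorem \ref{thm: 13}.
Theorem \ref{thm: volume} is proved in \S \ref{sec: volume},
and Theorems \ref{thm: slope} and \ref{thm: main} in \S \ref{sec: proof main}.

\section{The Hodge metric}\label{sec: metric}

In this section we fix coordinates on ${\D}$ and bound the log canonical divisor of a subvariety from below.

\subsection{Coordinates and curvature}\label{ssec: coordinates}

We put $V=L_{{\R}}$.
A point $z=[\omega]$ of ${\D}$ is a line in $V_{{\C}}$ with $(\omega, \omega)=0$ and $(\omega, \bar{\omega})>0$.
This line is the fiber of ${\LL}$, and $(\omega, \bar{\omega})$ is the Hodge metric.
Its curvature $\theta=-dd^c\log (\omega, \bar{\omega})$ is a K\"ahler form, where $dd^c=\frac{i}{2\pi}\partial\bar{\partial}$.

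Let $P_z\subset V$ be the positive plane spanned by ${\rm Re}\,\omega$ and ${\rm Im}\,\omega$.
Reversing the sign of the form on $P_z^{\perp}$ gives a Euclidean norm $\| \cdot \|_z$ on $V$, and hence on $\wedge^2V$.
On both spaces we have $|(v, v')|\leq \|v\|_z\|v'\|_z$.
For isotropic $v\in V$,
\begin{equation}\label{eqn: norm}
\|v\|_z^2 = 4|(v, \omega)|^2/(\omega, \bar{\omega}).
\end{equation}

We use two coordinate systems.
First let $x=[e]\in {\D}$ with $(e, \bar{e})=1$, and put $W=P_x^{\perp}$.
We write $\xi\cdot\xi'=-(\xi, \xi')$ and $|\xi|^2=\xi\cdot\bar{\xi}$ on $W_{{\C}}$.
The \textit{bounded coordinate} $\xi\in W_{{\C}}$ centered at $x$ is given by
\begin{equation}\label{eqn: bounded}
\omega = e+\xi+\tfrac{1}{2}(\xi\cdot\xi)\bar{e}, \qquad
(\omega, \bar{\omega}) = 1-|\xi|^2+\tfrac{1}{4}|\xi\cdot\xi|^2.
\end{equation}

Next let $l, l'\in V$ be isotropic with $(l, l')=1$.
The \textit{tube coordinate} $\tau\in \langle l, l'\rangle^{\perp}_{{\C}}$ is given by
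\begin{equation}\label{eqn: tube}
\omega = l'+\tau-\tfrac{1}{2}(\tau, \tau)l, \qquad (\omega, \bar{\omega})=2(y, y),
\end{equation}
where $y={\rm Im}\,\tau$ ranges over the positive cone of $\langle l, l'\rangle^{\perp}$.
The translation of $\tau$ by a real vector $v$ is the isometry $\exp (N_v)$, where $N_v(w)=(w, l)v-(w, v)l$.

\begin{lemma}\label{lem: curvature}
On every $p$-dimensional complex submanifold of an open set of ${\D}$ we have
$dd^c\log \det (\theta) \geq p\theta$.
\end{lemma}

\begin{proof}
We use the bounded coordinate centered at a given point of the submanifold.
The potential of $\theta$ is $|\xi|^2+\frac{1}{2}|\xi|^4-\frac{1}{4}|\xi\cdot\xi|^2+O(|\xi|^6)$,
so its Hermitian form at $\xi$ is
\begin{equation*}
\zeta\mapsto (1+|\xi|^2)|\zeta|^2+|\bar{\xi}\cdot\zeta|^2-|\xi\cdot\zeta|^2+O(|\xi|^4|\zeta|^2).
\end{equation*}
Parametrize the submanifold as $\xi=\xi_1+O(|t|^2)$, where $\xi_1=\sum_i t_i\zeta_i$ and $\zeta_1, \cdots, \zeta_p$ are orthonormal.
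If $\theta_0$ is the flat metric, then on the submanifold
\begin{equation*}
\log\det(\theta) = \log\det(\theta_0)+(p+1)|\xi_1|^2-\sum_{i}|\xi_1\cdot\zeta_i|^2+O(|t|^3).
\end{equation*}
The first term is plurisubharmonic, as $\det(\theta_0)$ is a sum of squared moduli of holomorphic functions.
The last sum is a Hermitian form in $t$, and is $\leq |\xi_1|^2$ by Bessel's inequality.
\end{proof}

\subsection{Models of subvarieties}\label{ssec: model}

Let $({\Yt}, \Delta)$ be a model of a subvariety of dimension $p$, and put ${\Yo}={\Yt}-\Delta$.
The map ${\Yo}\to {\FG}$ is proper.
We keep the notation ${\LL}$, $\theta$ for the pullbacks, and use the following standard facts.

\begin{enumerate}
\item[(M1)] ${\LL}$ is semiample and big on ${\Yt}$, and ${\LL}^p=\int_{{\Yo}}\theta^p$.
If $t$ is a local equation of $\Delta$, the Hodge norm of a local frame of ${\LL}$ and its inverse are bounded by a power of $|\log |t||$
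(\cite{Mu} \S 3, \cite{Ko} \S 5).
\item[(M2)] $\theta$ is bounded by a metric of Poincar\'e type along $\Delta$.
This follows from the Ahlfors-Schwarz lemma and Lemma \ref{lem: curvature} for curves.
\item[(M3)] Outside a subset of codimension $\geq 2$ in ${\Yt}$,
the map ${\Yo}\to {\FG}$ is given near each point of $\Delta=\{ t=0 \}$ by
\begin{equation*}
\tau = \frac{\log t}{2\pi i}\, v+\tau_0.
\end{equation*}
Here $\tau$ is a tube coordinate with ${\R}l$ a rational line,
$v\ne 0$ lies in the closure of the positive cone, $\exp(N_v)\in {\G}$, and $\tau_0$ is holomorphic across $\Delta$.
\end{enumerate}
For (M3), note that the rational map from ${\Yt}$ to a toroidal compactification is a morphism in codimension $1$.
Since ${\G}$ is neat, it lifts locally to one of the torus embeddings from which the compactification is built
(\cite{AMRT}, \cite{Ma2} \S 3.2).
There each character pulls back to a power of $t$ times a unit.

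\begin{lemma}\label{lem: log canonical}
The divisor $K_{{\Yt}}+\Delta-p{\LL}$ is pseudoeffective.
\end{lemma}

\begin{proof}
Let $\Omega$ and $e$ be local frames of $K_{{\Yt}}+\Delta$ and ${\LL}$.
The functions $w=\log (\theta^p/|\Omega|^2)+p\log \|e\|^2$ are the local weights of a singular metric on our line bundle over ${\Yo}$.
They are plurisubharmonic by Lemma \ref{lem: curvature}, with value $-\infty$ where $\theta$ degenerates.
By (M1) and (M2), $w+\varepsilon \log |t|$ is bounded above near $\Delta$ for every $\varepsilon>0$, and so is plurisubharmonic across $\Delta$.
Applying the maximum principle on polydiscs and letting $\varepsilon\to 0$, we see that $w$ is bounded above.
Hence the metric extends over ${\Yt}$ with semipositive curvature.
\end{proof}

\section{Heights of cusps}\label{sec: height}

In this section we define the height functions and construct a semipositive metric on ${\LL}-\Delta/13$.

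\subsection{Integrality}\label{ssec: integrality}

A \textit{cusp} is an isotropic subspace $C\subset L_{{\Q}}$ of dimension $r=1$ or $2$.
The letter $I$ always denotes a line, and $J$ a plane.
Let $a_C$ and $a_C^{\ast}$ be generators of $\wedge^r(C\cap L)$ and $\wedge^r(C\cap L^{\vee})$ pointing in the same direction.
We define $\nu_C\in \wedge^rC_{{\R}}$, up to sign, as their geometric mean:
$\nu_C\otimes \nu_C=a_C\otimes a_C^{\ast}$.
Then we put
\begin{equation*}
H_C(z)=\| \nu_C \|_z^{-1}, \qquad H(z)=\max_C H_C(z).
\end{equation*}
Cusps exist because $n\geq 3$.
We have $\|a_C^{\ast}\|_z\leq \|\nu_C\|_z\leq \|a_C\|_z$.
By the first inequality, only finitely many $H_C$ exceed a given positive number somewhere on a given compact set.
Hence $H$ is continuous and ${\G}$-invariant.
A vector of $L$ of norm $<1$ is isotropic.
So, by the second inequality, the nonzero vectors of $L$ have norm $\geq \min(1, H(z)^{-1})$.
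By Mahler's criterion (\cite{Bo} \S 8), the sets $\{ H\leq T\}$ are compact in ${\FG}$.

In the tube coordinate with $l=\nu_I$, \eqref{eqn: norm} and \eqref{eqn: tube} give
\begin{equation}\label{eqn: height tube}
H_I^2=\frac{(y, y)}{2}, \qquad H_J=\frac{(y, y)}{2(v_J, y)} \quad (J\supset I),
\end{equation}
where $\nu_J=\pm l\wedge v_J$ with $v_J$ on the boundary of the positive cone.

\begin{lemma}\label{lem: integral}
(1) If $\dim C=\dim C'$, then $(\nu_C, \nu_{C'})^2\in {\Z}$.
For planes, $(\nu_J, \nu_{J'})=0$ only if $J\cap J'\ne 0$.

(2) Let $l=\nu_I$, and let $v\ne 0$ be a vector in the closed positive cone with $\exp(N_v)\in {\OL}$.
Then either $(v, v)\geq 1$, or $v=\kappa v_J$ for some $J\supset I$ and $\kappa\geq 1$.
\end{lemma}

\begin{proof}
(1) We have $(\nu_C, \nu_{C'})^2=(a_C, a_{C'}^{\ast})(a_C^{\ast}, a_{C'})\in{\Z}$.
If $(\nu_J, \nu_{J'})=0$, some nonzero vector of $J$ is orthogonal to $J'$.
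It lies in $J'$ because $J'$ is maximal isotropic.

(2) Put $\gamma=\exp(N_v)$.
The map $(\gamma-1)^2=N_v^2$ preserves $L$, and sends $w$ to $-(v, v)(w, a_I^{\ast})a_I$.
As $a_I\in L$ and $a_I^{\ast}\in L^{\vee}$ are primitive, we get $(v, v)\in {\Z}$.
If $(v, v)=0$, the image of $N_v=\gamma-1$ is a cusp $J$, and $v=\kappa v_J$ with $\kappa>0$.
As an element of ${\rm End}(L)=L\otimes L^{\vee}$, the tensor $N_v=v\otimes l-l\otimes v$ lies in $(J\cap L)\otimes (J\cap L^{\vee})$.
Its determinant $\kappa^2\nu_J\otimes \nu_J$ is therefore an integral multiple of $a_J\otimes a_J^{\ast}$, that is, $\kappa^2\in {\Z}$.
\end{proof}

\begin{lemma}\label{lem: separation}
The following hold at every point of ${\D}$.

(1) If $\dim C=\dim C'$ and $(\nu_C, \nu_{C'})\ne 0$, then $H_CH_{C'}\leq 1$.

(2) If $I\ne I'$ lie in $J$, then $H_IH_{I'}\leq H_J$.

(3) If $J\ne J'$ contain $I$, then $H_JH_{J'}\leq H_I^2$.

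(4) If $I\not\subset J$, there is a plane $J'$ with $H_I^2H_J\leq H_{J'}$.
\end{lemma}

\begin{proof}
(1) follows from Lemma \ref{lem: integral} (1).

(2) The vectors $a_I\wedge a_{I'}$ and $a_I^{\ast}\wedge a_{I'}^{\ast}$ are nonzero integral multiples of $a_J$ and $a_J^{\ast}$.
Hence $\|\nu_J\|\leq \|\nu_I\wedge \nu_{I'}\|\leq \|\nu_I\|\|\nu_{I'}\|$.

(3) Write $\nu_J=\nu_I\wedge v$ and $\nu_{J'}=\nu_I\wedge v'$ with $v, v'$ orthogonal to $\nu_I$ for the Euclidean norm.
Modulo $I$, the vector $v$ is the geometric mean of a vector of $J\cap L$ and a vector of $J\cap L^{\vee}$, and similarly for $v'$.
Thus $(v, v')^2\in {\Z}$ as before.
It is nonzero because $J+J'$ is not isotropic.
So $\|\nu_J\|\|\nu_{J'}\|=\|\nu_I\|^2\|v\|\|v'\|\geq \|\nu_I\|^2$.

(4) Put $I'=J\cap I^{\perp}$, which is a line, and $J'=I+I'$.
By (2) and (3) we have $H_I^2H_{I'}^2\leq H_{J'}^2$ and $H_JH_{J'}\leq H_{I'}^2$.
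Multiplying these gives the assertion.
\end{proof}

\subsection{Modification of the Hodge metric}\label{ssec: potential}

Let $\phi(u)=0$ for $u\leq 1$ and $\phi(u)=u-1-\log u$ for $u\geq 1$.
The function $\ell(u)=\log u+\phi(u)$ is increasing, concave and $C^1$.
It is the logarithm continued by its tangent line, as in \cite{BT}.
We combine the two types of cusps in the manner of the canonical polygon of reduction theory (\cite{Gr}).
Put
\begin{equation*}
\Psi(A, B)=
\begin{cases}
2\phi(A), & B\leq A, \\
\phi(B)+\phi(A^2/B), & B\geq A.
\end{cases}
\end{equation*}
The first derivatives agree along $A=B$, so $\Psi$ is $C^1$.
Since $\phi(e^u)$ is convex and nondecreasing in $u$, we have
\begin{equation}\label{eqn: Psi lower}
\Psi(A, B)\geq \max (2\phi(A), \phi(B)).
\end{equation}
Let $a=1.01^2$ and $b=1.01^3$. Then $1<a<b<a^2$ and $4\pi b<13$.
We define ${\G}$-invariant continuous functions on ${\D}$ by
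\begin{equation*}
A=\max_I H_I/a, \qquad B=\max_J H_J/b, \qquad \psi=\Psi(A, B),
\end{equation*}
with $B=0$ if there is no isotropic plane. Note that $\psi=0$ where $H<1$.

\begin{proposition}\label{prop: psh}
We have $\theta-dd^c\psi\geq 0$ as currents on ${\D}$.
\end{proposition}

\begin{proof}
Fix $z\in {\D}$. Lemma \ref{lem: separation} has three consequences at $z$.

(i) If $A^2\geq \max(B, 1)$, the line $I$ attaining $A$ is unique.
Indeed, two such lines would give $a^2A^2\leq 1$ by (1), or $a^2A^2\leq bB$ by (2).

(ii) If $B\geq \max(A, 1)$, the plane $J$ attaining $B$ is unique.
Indeed, two such planes would give $b^2B^2\leq 1$ by (1), or $bB\leq aA$ by (3).

(iii) If both conditions hold, then $I\subset J$.
This follows from (4), since $H_I>1$ and $H_J$ is maximal.

If $A^2<\max(B, 1)$ at $z$, then $\psi=\phi(B)$ near $z$, and either $B<1$ or (ii) applies.
Otherwise (i) applies, and either $B<A$ or (iii) applies.
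So $\psi$ is equal near $z$ to one of
\begin{equation*}
0, \qquad \phi(H_J/b), \qquad 2\phi(H_I/a), \qquad \Psi(H_I/a, H_J/b) \quad (I\subset J).
\end{equation*}
The first case is trivial. In the second case we choose any $I\subset J$.
In the tube coordinate with $l=\nu_I$, the current $\theta-dd^c\psi$ has the potential $-f$, where
$f=2\log (H_I/a)+\psi$ depends only on $y$.
It suffices to show that $f$ is concave near the given point.

The function $H_I$ is concave by \eqref{eqn: height tube}, which settles the third case $f=2\ell(H_I/a)$.
Put $y_1=H_J/b$ and $y_2=(H_I/a)^2/y_1$.
By \eqref{eqn: height tube}, $y_2$ is linear.
In linear coordinates with $(y, y)=2u_1u_2-|w|^2$ and $(v_J, y)=u_2$ we have $H_J=u_1-|w|^2/2u_2$, so $y_1$ is concave.
This settles the second case $f=\ell(y_1)+\log y_2$.
In the last case, $f$ is $C^1$, and agrees with the concave function $\ell(y_1)+\ell(y_2)$ where $y_1\geq y_2$
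and with the concave function $2\ell(H_I/a)$ where $y_1\leq y_2$.
On a segment, $y_1-y_2$ vanishes identically or at finitely many points.
Hence the derivative of $f$ along the segment is nonincreasing.
\end{proof}

\subsection{Proof of Theorem \ref{thm: 13}}\label{ssec: 13}

\begin{proposition}\label{prop: 13}
On every model of a subvariety of dimension $p$, the ${\Q}$-divisor ${\LL}-\Delta/13$ is big, and
\begin{equation*}
\vol ({\LL}-\Delta/13) \: \geq \: \int_{{\Yo}\cap \{ H<1 \} }\theta^p.
\end{equation*}
\end{proposition}

\begin{proof}
Consider a point of $\Delta$ as in (M3), with $l=\nu_I$.
We have $y=sv+y_0$, where $s=-\frac{1}{4\pi}\log |t|^2$ and $y_0={\rm Im}\,\tau_0$ is bounded.
We apply Lemma \ref{lem: integral} (2) and \eqref{eqn: height tube}.
If $(v, v)\geq 1$, then $H_I\geq s/\sqrt{2}-O(1)$.
If $v=\kappa v_J$, the pluriharmonic function $(v_J, y_0)$ equals $(v_J, y)>0$ off $\Delta$, so it is also positive on $\Delta$.
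Hence $H_J=\kappa s+O(1)$.
In both cases \eqref{eqn: Psi lower} gives
\begin{equation*}
\psi \geq s/b-O(\log s).
\end{equation*}

Let $e$ be a local frame of ${\LL}$, and $0<\kappa'<1/(4\pi b)$ a rational number.
The function $-\log \|e\|^2-\psi-\kappa'\log|t|^2$ is plurisubharmonic off $\Delta$ by Proposition \ref{prop: psh}.
By (M1) and the above estimate, it is bounded above near the points in (M3).
So it extends plurisubharmonically across them, and then across the remaining set of codimension $\geq 2$.
We obtain a closed positive current in the class of ${\LL}-\kappa'\Delta$ which equals $\theta$ on ${\Yo}\cap \{ H<1\}$.

As ${\LL}$ is big and we may take $\kappa'>1/13$, the divisor ${\LL}-\Delta/13$ is big.
By Boucksom's theorem (\cite{Bou} Theorem 1.2), the volume of a line bundle is at least $\int T_{ac}^p$
for the absolutely continuous part $T_{ac}$ of any closed positive current in its class.
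Taking $\kappa'=1/13$ gives the inequality.
\end{proof}

For $p\geq 13$, the divisor
\begin{equation*}
K_{{\Yt}}=(K_{{\Yt}}+\Delta-p{\LL})+(p-13){\LL}+(13{\LL}-\Delta)
\end{equation*}
is big by Lemma \ref{lem: log canonical} and Proposition \ref{prop: 13}.
This proves Theorem \ref{thm: 13}.
\qed

\section{Volume near the cusps}\label{sec: volume}

In this section we prove Theorem \ref{thm: volume}.
The first two subsections concern Euclidean spaces only.
No constant in this section depends on the dimension of the ambient space.

\subsection{Smoothing a maximum}\label{ssec: smoothing}

We will use the following gluing procedure twice.

\begin{lemma}\label{lem: glue}
Let a group $G$ act properly discontinuously on a manifold, $U$ be a $G$-invariant continuous function,
$X$ be a compact subset, and $m>0$.
Suppose that each $x\in X$ has a relatively compact open neighborhood $B_x$ and a continuous function $f_x\geq U$ on $\bar{B}_x$
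with $f_x(x)<U(x)+m$ and $f_x>U+m$ on $\partial B_x$.
Then there is a $G$-invariant function $h$ on a neighborhood of $GX$ with $U\leq h<U+m$,
which is locally the minimum of finitely many $G$-translates of the $f_x$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many of the sets $\{ f_x<U+m \}$, and let $O$ be the union of their translates.
For $z\in O$, let $h(z)$ be the least value at $z$ of those translates of the chosen $f_x$ that are defined at $z$.
The family of their domains is locally finite.
As $h<U+m$, no function contributes to the minimum near the boundary of its domain.
\end{proof}

\begin{definition}
Let $\mathcal{A}$ be a compact family of affine functions on a Euclidean space, with gradients of norm $\leq 1$.
We write $\max\mathcal{A}$ for their pointwise maximum.
We call $f\in \mathcal{A}$ \textit{$\eta$-optimal} at $x$ if $f(x)\geq \max\mathcal{A}(x)-\eta$.
The family is \textit{$(\eta, \varepsilon, M)$-tame} if for every $x$ there are $M$ vectors of norm $\leq 1$
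such that the gradient of each $\eta$-optimal function at $x$ is within $\varepsilon$ of one of them.
\end{definition}

A union of $j$ such families is $(\eta, \varepsilon, jM)$-tame.

\begin{lemma}\label{lem: smoothing}
Let $0<\beta, \eta\leq 1$, $M\geq 2$, and let $\mathcal{A}$ be $(\eta, \varepsilon, M)$-tame with $\varepsilon=\beta\eta/40$.
Put $s=40\log M/(\beta\eta^2)$.
There is a function $F$ near the closed unit ball with $\max\mathcal{A}\leq F\leq \max\mathcal{A}+\beta$,
which is locally the minimum of finitely many smooth functions $f$ satisfying
\begin{equation*}
|\nabla f|\leq 2, \qquad {\rm Hess}(f)=\beta \cdot {\rm id}+\Theta, \quad \Theta\geq 0, \quad \tr\,\Theta\leq s.
\end{equation*}
\end{lemma}

\begin{proof}
Let $w_1, \cdots, w_M$ be the vectors attached to $x$. For $|\zeta|\leq \eta/2$ we put
\begin{equation*}
f_x(x+\zeta)=\max\mathcal{A}(x)+\varepsilon\eta+\frac{1}{s}\log \sum_{i}e^{s\, w_i\cdot\zeta}+\frac{\beta}{2}|\zeta|^2.
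\end{equation*}
A function attaining $\max\mathcal{A}(x+\zeta)$ is $\eta$-optimal at $x$.
Hence $f_x\geq \max\mathcal{A}+\beta|\zeta|^2/2$, while $f_x(x)=\max\mathcal{A}(x)+\beta\eta^2/20$.
So Lemma \ref{lem: glue} applies, with $G$ trivial and $m=\beta\eta^2/10$.
The gradient of the logarithmic term is the mean of the $w_i$ for some probability weights,
and its Hessian is $s$ times their covariance. This gives the bounds.
\end{proof}

\subsection{Quantized configurations}\label{ssec: Ramsey}

Let $W$ be a Euclidean space and $r=1$ or $2$.
We give ${\rm Hom}({\R}^r, W)$ the inner product $\langle g, g'\rangle=\tr({}^tg g')$.
For an $r\times r$ matrix $T$ we write $Q(T)=\det(1-T)^2$.

\begin{definition}
A nonempty finite set $S$ of isometric embeddings ${\R}^r\to W$ is \textit{$(\lambda_0, K)$-quantized} if
\begin{itemize}
\item for some $\lambda\geq \lambda_0$, all numbers $Q({}^tgg')$ with $g, g'\in S$ are within $1/K$ of $\lambda{\Z}$, and
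\item in the case $r=2$, we have $Q({}^tgg')\geq \lambda_0$ whenever $g\ne g'$.
\end{itemize}
\end{definition}

The next proposition is the key step. It puts no bound on the cardinality of $S$, and $\eta$ does not depend on $\varepsilon$.

\begin{proposition}\label{prop: Ramsey}
Let $0<\beta, \lambda_0\leq 1$, $\varepsilon>0$ and $\eta=\beta\lambda_0/4$.
There are $K$ and $M$, depending only on $\beta, \lambda_0, \varepsilon$, with the following property.
For every $(\lambda_0, K)$-quantized set $S$ and every unit vector $t\in {\R}^r$,
there is an $(\eta, \varepsilon, M)$-tame family $\mathcal{A}$ on $W$ such that
\begin{equation*}
\sigma\leq \max\mathcal{A}\leq \sigma+\beta, \qquad \textrm{where} \quad \sigma(x)=\max_{g\in S}\, (gt)\cdot x.
\end{equation*}
\end{proposition}

\begin{proof}
We take $K$ to be a large integer.
The symbol $o(1)$ denotes a quantity bounded by a function of $K, \beta, \lambda_0, \varepsilon$ alone which tends to $0$ as $K\to \infty$.

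For a probability measure $\mu$ on $S$, let $m_{\mu}\in {\rm Hom}({\R}^r, W)$ be its mean and
$c_{\mu}$ be the operator norm of its covariance.
Thus $c_{\mu}$ is the largest variance of $\langle g, X\rangle$ for a unit vector $X$.
The symmetric matrix $T_{\mu}={}^tm_{\mu}m_{\mu}$ satisfies $0\leq T_{\mu}\leq 1$, so $0\leq Q(T_{\mu})\leq 1$.
Let $\mathcal{A}$ consist of the functions
\begin{equation*}
f_{\mu}(x)=(m_{\mu}t)\cdot x+\beta Q(T_{\mu})-Kc_{\mu}.
\end{equation*}
We have $f_{\mu}\leq \sigma+\beta-Kc_{\mu}$, and the Dirac measures show that $\max\mathcal{A}\geq \sigma$.
This gives the required inequalities.
It also shows that $c_{\mu}\leq 2/K$ if $f_{\mu}$ is $\eta$-optimal at some point.
It remains to prove tameness.

\textit{Step 1.}
If $c_{\mu}=o(1)$, then
\begin{equation}\label{eqn: typical}
T_{\mu}={}^tgg'+o(1) \quad \textrm{for some} \: \: g, g'\in S.
\end{equation}
Indeed, choose $g, g'$ independently according to $\mu$.
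Then ${}^tgg'-T_{\mu}={}^t(g-m_{\mu})g'+{}^tm_{\mu}(g'-m_{\mu})$,
and every entry of either summand has second moment $\leq c_{\mu}$.
In particular, $Q(T_{\mu})$ is within $o(1)$ of $\lambda{\Z}$.

\textit{Step 2.}
Put $N=K^2$.
Suppose that at some $x$ there are $M$ measures whose functions are $\eta$-optimal and whose means have mutual distance $\geq \varepsilon$.
We choose $M$ so large, depending only on $N$, that the pigeonhole principle and Ramsey's theorem give
$N$ of them, say $\mu_1, \cdots, \mu_N$, with the following properties.
Writing $m_i=m_{\mu_i}$ and $T_i=T_{\mu_i}$,
all $T_i$ are within $1/N$ of $T_1$, and all $\langle m_i, m_j\rangle$ with $i\ne j$ are within $1/N$ of one number in $[-2, 2]$.

Let $\mu=\frac{1}{N}\sum_i\mu_i$.
Its covariance is the average of the covariances of the $\mu_i$, plus the covariance of the uniform measure on $m_1, \cdots, m_N$.
The norm of the latter is
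\begin{equation*}
\frac{1}{N}\max \Bigl\{ \: \Bigl| \sum_i u_im_i \Bigr|^2 \: : \: \sum_i u_i=0, \: \sum_i u_i^2=1 \Bigr\} \: \leq \: \frac{5}{N},
\end{equation*}
because the condition $\sum u_i=0$ allows us to subtract a constant from all $\langle m_i, m_j\rangle$.
Hence
\begin{equation}\label{eqn: covariance}
c_{\mu}\leq \frac{1}{N}\sum_ic_{\mu_i}+\frac{5}{N}=o(1).
\end{equation}
Furthermore
\begin{equation}\label{eqn: Tmu}
1-T_{\mu}=(1-T_1)+E+o(1), \qquad E=\frac{1}{N}\sum_i{}^t(m_i-m_{\mu})(m_i-m_{\mu}).
\end{equation}
Here $E\geq 0$ and $\tr\, E=\frac{1}{2N^2}\sum_{i,j}|m_i-m_j|^2\geq \varepsilon^2/4$.

\textit{Step 3.}
We claim that
\begin{equation}\label{eqn: increase}
Q(T_{\mu})-Q(T_1)\geq \min (\lambda_0, \lambda_0\varepsilon^4/16)-o(1).
\end{equation}
For $r=1$ this is immediate from \eqref{eqn: Tmu}.
Let $r=2$. By \eqref{eqn: typical}, each of $T_1$, $T_{\mu}$ either has $Q\geq \lambda_0-o(1)$ or equals $1+o(1)$.
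Suppose that $Q(T_1)\geq \lambda_0-o(1)$.
The eigenvalues of $1-T_1$ lie in $[0, 1]$, so both are $\geq \sqrt{\lambda_0}-o(1)$. Then
\begin{equation*}
\det(1-T_1+E)\geq \det(1-T_1)+(\sqrt{\lambda_0}-o(1))\, \tr\, E,
\end{equation*}
which gives \eqref{eqn: increase}.
Suppose next that $T_1=1+o(1)$.
Then $Q(T_1)=o(1)$, and $\tr(1-T_{\mu})\geq \varepsilon^2/4-o(1)$ by \eqref{eqn: Tmu}.
For large $K$ this forces $Q(T_{\mu})\geq \lambda_0-o(1)$, and \eqref{eqn: increase} holds again.

\textit{Step 4.}
By Step 1, the left side of \eqref{eqn: increase} is within $o(1)$ of $\lambda{\Z}$.
So for large $K$ it is in fact $\geq \lambda_0-o(1)$.
Since $Q(T_i)=Q(T_1)+o(1)$, we deduce from \eqref{eqn: covariance} that
\begin{equation*}
f_{\mu}(x)\geq \frac{1}{N}\sum_if_{\mu_i}(x)+\beta\lambda_0-o(1)-\frac{5K}{N}
\geq \max\mathcal{A}(x)+\frac{3}{4}\beta\lambda_0-o(1).
\end{equation*}
This is absurd for large $K$.
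Thus a maximal $\varepsilon$-separated set of means of $\eta$-optimal measures has fewer than $M$ elements.
Applying these means to $t$ gives the vectors required for tameness.
\end{proof}

\subsection{A superharmonic height}\label{ssec: barrier}

We return to ${\D}$. Put
\begin{equation*}
u_I=\log H_I+2, \qquad u_J=\log H_J, \qquad U=\max_C u_C.
\end{equation*}
Then $\log H\leq U\leq \log H+2$.
The shift in $u_I$ will prevent two intersecting planes from competing for the maximum.

\begin{proposition}\label{prop: barrier}
There are absolute constants $c_1, c_2>0$, and for each $R>0$ a constant $p_1(R)$, with the following property.
For every $T>0$ there is a ${\G}$-invariant function $h$ on a neighborhood of $\{ -R\leq U\leq T\}$ with $U\leq h<U+1$,
which is locally the minimum of finitely many smooth functions $f$ satisfying
\begin{equation}\label{eqn: drift}
dd^cf\wedge \theta^{p-1}\leq -c_1\theta^p, \qquad
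\frac{i}{2\pi}\partial f\wedge \bar{\partial}f\wedge \theta^{p-1}\leq \frac{c_2}{p}\theta^p
\end{equation}
on all complex submanifolds of dimension $p\geq p_1(R)$.
\end{proposition}

\begin{proof}
We fix $\rho=10^{-2}$ and $\beta=10^{-7}$. Put
\begin{equation*}
\lambda_0=e^{-4R-12}, \qquad \eta=\beta\lambda_0/4, \qquad \varepsilon=\beta\eta/40,
\end{equation*}
and take $K, M$ from Proposition \ref{prop: Ramsey}. They depend only on $R$.
Let $x\in {\D}$ be a point with $U(x)\geq -R$.
We construct a function $f_x$ on the ball $|\xi|\leq \rho$ in the bounded coordinate \eqref{eqn: bounded} centered at $x$.

\textit{Step 1: variation of the heights.}
A cusp $C$ of dimension $r$ is isotropic, so $C_{{\R}}$ is the image of $\alpha_C+g_C$
for some isometric embeddings $\alpha_C\colon {\R}^r\to P_x$ and $g_C\colon {\R}^r\to W$.
For $r=2$ we use the same $\alpha_C$ for all $C$.
The vector $v=(\alpha_C+g_C)t/\sqrt{2}$ has $\|v\|_x=|t|$, and
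\begin{equation*}
2(v, \omega)=\sqrt{2}\,(\alpha_Ct, e)-\sqrt{2}\,(g_Ct)\cdot\xi+\tfrac{1}{\sqrt{2}}(\xi\cdot\xi)(\alpha_Ct, \bar{e}).
\end{equation*}
As a map ${\R}^r\to {\C}$, this is an isometric embedding plus a perturbation of norm at most
$\kappa=\sqrt{2}\,|{}^tg_C\xi|+\frac{1}{2}|\xi\cdot\xi|\leq 2\rho$.
It multiplies $r$-dimensional volumes by a factor between $(1-\kappa)^r$ and $(1+\kappa)^r$.
By \eqref{eqn: norm} we obtain
\begin{equation*}
\Bigl| u_C(\xi)-u_C(x)-\frac{r}{2}\log (\omega, \bar{\omega}) \Bigr| \leq 4\kappa.
\end{equation*}
In particular $|u_C(\xi)-u_C(x)|\leq 1/2$.
So the maximum $U(\xi)$ is attained in the finite set
\begin{equation*}
\mathcal{C}=\{ \: C \: | \: u_C(x)\geq U(x)-1 \: \}.
\end{equation*}
Let $\sigma(\xi)$ be the maximum of $(g_Ct)\cdot {\rm Re}\,\xi$ and $(g_Ct)\cdot {\rm Im}\,\xi$,
where $C\in \mathcal{C}$ and $\pm t$ is a standard basis vector of ${\R}^r$.
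Then $|{}^tg_C\xi|\leq 2\sigma(\xi)$ for $C\in\mathcal{C}$. Using \eqref{eqn: bounded}, we get
\begin{equation}\label{eqn: U upper}
U(\xi)\leq U(x)-\tfrac{1}{3}|\xi|^2+12\sigma(\xi)+2|\xi\cdot\xi|.
\end{equation}

\textit{Step 2: quantization.}
All heights in this step are evaluated at $x$.
For $C, C'\in \mathcal{C}$ of the same dimension $r$ we have
\begin{equation}\label{eqn: quantization}
\det ({}^t\alpha_C\alpha_{C'}-{}^tg_Cg_{C'})^2=4^rH_C^2H_{C'}^2(\nu_C, \nu_{C'})^2.
\end{equation}
The left side is at most $16$, the number $(\nu_C, \nu_{C'})^2$ is an integer, and $H_C^4\geq \lambda_0$.
If two distinct planes $J, J'\in \mathcal{C}$ contained a line $I$,
Lemma \ref{lem: separation} (3) would give $u_I(x)\geq U(x)+1$, which is impossible.
So $(\nu_J, \nu_{J'})\ne 0$ by Lemma \ref{lem: integral}, and $Q({}^tg_Jg_{J'})\geq \lambda_0$.

For fixed $r$, the numbers $\log H_C$ lie in an interval of length $1$, and $\alpha_C$ is either fixed or a point of a circle.
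We can therefore divide $\mathcal{C}$ into $O(K^2)$ classes, in each of which $r$ is constant and
$\alpha_C$ and $\log H_C$ vary by at most a small absolute multiple of $1/K$.
By \eqref{eqn: quantization}, the $g_C$ in one class form a $(\lambda_0, K)$-quantized set,
with $\lambda=4^rH_{C_0}^4$ for any member $C_0$ of the class.

We apply Proposition \ref{prop: Ramsey} to each class and each $t$, pull the resulting families back to $W_{{\C}}$
by ${\rm Re}$ and ${\rm Im}$, and take their union.
This is an $(\eta, \varepsilon, M')$-tame family with $M'=O(K^2M)$, whose maximum lies between $\sigma$ and $\sigma+\beta$.
Let $F$ be the function given by Lemma \ref{lem: smoothing}. Then $\sigma\leq F\leq \sigma+2\beta$.

\textit{Step 3: gluing.}
We define
\begin{equation*}
f_x(\xi)=U(x)-\tfrac{1}{4}|\xi|^2+12F(\xi)+2\sqrt{|\xi\cdot\xi|^2+\beta^2}.
\end{equation*}
By \eqref{eqn: U upper} we have $f_x\geq U+|\xi|^2/12$.
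At $\xi=0$ we have $f_x\leq U(x)+26\beta<U(x)+\rho^2/24$.
The set $\{ -R\leq U\leq T\}$ is compact modulo ${\G}$.
So Lemma \ref{lem: glue} with $m=\rho^2/24$ produces $h$.

It remains to check \eqref{eqn: drift} for the functions $f$ obtained from $f_x$ by replacing $F$ with one of its smooth pieces.
On $|\xi|\leq \rho$, the metric $\theta$ lies between $1/2$ and $2$ times the flat metric, by \eqref{eqn: bounded}.
The gradient of $f$ is bounded by an absolute constant, which gives the second inequality.
The last term of $f_x$ is a fixed smooth convex function of the holomorphic function $\xi\cdot\xi$,
so its Levi form is semipositive, of rank $\leq 1$, and bounded.
By Lemma \ref{lem: smoothing}, the Levi form of $f$ is therefore at most $-\frac{1}{5}|\zeta|^2+\Theta(\zeta)$,
where $\Theta\geq 0$ has trace bounded by a constant $M''$ depending only on $R$.
On a $p$-dimensional submanifold this gives
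\begin{equation*}
dd^cf\wedge \theta^{p-1}\leq \Bigl( -\frac{1}{10}+\frac{2M''}{p} \Bigr) \theta^p.
\end{equation*}
We take $c_1=1/20$ and $p_1(R)=40M''$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: volume}}\label{ssec: proof volume}

Choose $R>2$ with $e^{-c_1(R-2)/(2c_2)}\leq \delta$, and assume $p\geq \max (p_1(R), 4c_2/c_1)$.
Put $k=c_1p/(2c_2)\geq 2$.
Let $T>2$, and take $h$ from Proposition \ref{prop: barrier}.

We choose a smooth function $\chi$ on ${\R}$ with $\chi'(u)=e^{ku}\chi_0(u)$, where $\chi_0$ vanishes outside $[1-R, T]$,
increases to $1$ on $[1-R, 2-R]$ with derivative $\leq 2$, equals $1$ on $[2-R, T-1]$, and decreases on $[T-1, T]$.
Then
\begin{equation*}
\chi''\leq k\chi'+2e^{k(2-R)}.
\end{equation*}
Since $U\leq h<U+1$, the function $\chi(h)$ is constant where $U<-R$ and where $U>T$.
So it extends to all of ${\FG}$, and differs by a constant from a function with compact support.
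We extend $\chi'(h)$ by zero.

Let $({\Yt}, \Delta)$ be a model of $Y$. We claim that, as currents on ${\Yo}$,
\begin{equation}\label{eqn: current}
dd^c\chi(h)\wedge \theta^{p-1}\leq \Bigl( -\frac{c_1}{2}\chi'(h)+\frac{2c_2}{p}e^{k(2-R)} \Bigr) \theta^p.
\end{equation}
If $h$ is replaced by a smooth function satisfying \eqref{eqn: drift}, this follows from the chain rule
where ${\Yo}\to {\FG}$ is immersive, and everywhere by continuity.
In general, $h=\min_i f_i$ is locally the uniform limit of $h_s=-\frac{1}{s}\log \sum_i e^{-sf_i}$ as $s\to \infty$.
The form $\partial h_s$ is a convex combination of the $\partial f_i$,
and $dd^ch_s$ is at most the same combination of the $dd^cf_i$.
Hence $h_s$ satisfies \eqref{eqn: drift}, and \eqref{eqn: current} follows in the limit.

As ${\Yo}\to {\FG}$ is proper, the left side of \eqref{eqn: current} has integral $0$ by Stokes' theorem.
Therefore
\begin{equation*}
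\int_{{\Yo}}\chi'(h)\theta^p \: \leq \: \frac{2}{k}e^{k(2-R)}\int_{{\Yo}}\theta^p \: \leq \: \delta^p\int_{{\Yo}}\theta^p.
\end{equation*}
We have $\chi'(h)\geq 1$ where $0\leq U\leq T-2$, and $U\geq 0$ where $H\geq 1$.
Letting $T\to \infty$ proves the theorem.
\qed

\section{Low slope and the exceptional locus}\label{sec: proof main}

In this section we deduce Theorem \ref{thm: slope} from Theorem \ref{thm: volume},
and then prove a more precise form of Theorem \ref{thm: main}.

\subsection{Proof of Theorem \ref{thm: slope}}\label{ssec: dilation}

\begin{lemma}\label{lem: dilation}
Let ${\LL}$ be a semiample and $D$ an effective ${\Q}$-divisor on a smooth projective variety of dimension $p$.
For every rational number $t\geq 1$,
\begin{equation*}
{\LL}^p-\vol({\LL}-tD) \: \leq \: t^p\bigl( {\LL}^p-\vol({\LL}-D) \bigr).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that ${\LL}-D$ is big.
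By Fujita's approximation theorem (\cite{Laz} Theorem 11.4.4), after pulling back to a smooth birational model we can write
${\LL}=A+E$, where $E\geq D$ and $A$ is a nef ${\Q}$-divisor with $A^p$ as close to $\vol({\LL}-D)$ as we like.
It suffices to prove that $\vol({\LL}-tE)\geq {\LL}^p-t^p({\LL}^p-A^p)$.
By scaling we may assume that $A$, $E$ are integral and ${\LL}$ is base point free.

For $j\geq k$ we have $k{\LL}-jE=jA-(j-k){\LL}$.
Multiplying by a general section of $(j-k){\LL}$, and using the asymptotic Riemann-Roch formula for nef divisors
(\cite{Laz} Corollary 1.4.41), we get
\begin{equation*}
h^0(E, k{\LL}-jE)\leq h^0(E, jA)=\frac{A^{p-1}\cdot E}{(p-1)!}j^{p-1}+O(j^{p-2}).
\end{equation*}
The left side bounds $h^0(k{\LL}-jE)-h^0(k{\LL}-(j+1)E)$.
Summing over $k\leq j<tk$ and letting $k\to \infty$ gives
\begin{equation*}
\vol({\LL}-tE)\geq A^p-(t^p-1)A^{p-1}\cdot E.
\end{equation*}
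Finally, $A^{p-1}\cdot E\leq \sum_{i=0}^{p-1}{\LL}^i\cdot A^{p-1-i}\cdot E={\LL}^p-A^p$.
\end{proof}

Let $\delta=1/(14c)$ and $d(c)=\max(1, p(\delta))$.
Consider a model of a subvariety of dimension $p>d(c)$.
By (M1), Proposition \ref{prop: 13} and Theorem \ref{thm: volume}, we have
${\LL}^p-\vol({\LL}-\Delta/13)\leq \delta^p{\LL}^p$.
Lemma \ref{lem: dilation} with $t=13c$ then gives
\begin{equation*}
\vol({\LL}-c\Delta)\geq \bigl( 1-(13/14)^p \bigr) {\LL}^p>0.
\end{equation*}
This proves Theorem \ref{thm: slope}.
\qed

\subsection{Proof of Theorem \ref{thm: main}}\label{ssec: proof main}

\begin{theorem}\label{thm: full}
Let $c\geq 3$ be a rational number.
There is an algebraic subset $Z_c\subset {\FG}$ of dimension $\leq d(c)$ such that
every subvariety $Y\not\subset Z_c$ has a model $({\Yt}, \Delta)$ with the following properties.

(1) ${\LL}-c\Delta$ is ${\Q}$-effective.

(2) $K_{{\Yt}}-(\dim (Y)-1/c){\LL}$ is pseudoeffective. In particular, $Y$ is of general type.

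(3) ${\Yt}$ is Kobayashi hyperbolic modulo a proper algebraic subset.
In particular, it contains no Zariski dense entire curve.
\end{theorem}

\begin{proof}
Call a subvariety \textit{bad} if it has no model satisfying (1).
Let $Z_c$ be the Zariski closure of the union of the bad subvarieties.
Suppose that $Z_c$ has an irreducible component $Y_1$ of dimension $>d(c)$, and let $({\Yt}_1, \Delta_1)$ be a model of $Y_1$.
By Theorem \ref{thm: slope}, some multiple of ${\LL}-c\Delta_1$ has a nonzero section $s$.
Let $Z'\subsetneq Y_1$ be the union of the image of ${\rm div}(s)$ and the locus over which the resolution is not an isomorphism.
A subvariety $Y\subset Y_1$ not contained in $Z'$ has a model $({\Yt}, \Delta)$ mapping to ${\Yt}_1$.
The pullback of $s$ is nonzero and the pullback of $\Delta_1$ is $\geq \Delta$, so $Y$ is not bad.
Thus every bad subvariety lies in $Z'$ or in another component of $Z_c$.
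This contradicts the definition of $Z_c$. Hence $\dim(Z_c)\leq d(c)$.

It remains to deduce (2) and (3) from (1).
Assertion (2) follows by adding $\frac{1}{c}({\LL}-c\Delta)$ to the divisor in Lemma \ref{lem: log canonical}.

For (3) we follow the argument of \cite{Ro}, \cite{Ca}.
Let $s\ne 0$ be a section of $k{\LL}$ vanishing to order $\geq 3k$ along $\Delta$, and put $\theta'=\|s\|^{1/k}\theta$.
By (M1) and (M2), $\|s\|$ is bounded and $\theta'$ extends by zero to a continuous semipositive form on ${\Yt}$.
It is positive definite outside a proper algebraic subset $Z''$.
Let $f$ be a holomorphic map from the unit disc to ${\Yt}$ with $f^{\ast}\theta'=w\cdot i\, dt\wedge d\bar{t}\not\equiv 0$.
By Lemma \ref{lem: curvature} for $p=1$, away from the isolated zeros of $w$ we have
\begin{equation*}
dd^c\log w \: \geq \: f^{\ast}\theta-\tfrac{1}{2}f^{\ast}\theta \: \geq \: \tfrac{1}{2}(\sup \|s\|)^{-1/k}f^{\ast}\theta'.
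\end{equation*}
As $w$ is continuous, $\log w$ is subharmonic on the whole disc, and the resulting lower bound holds there in the sense of currents.
By the Ahlfors-Schwarz lemma (\cite{De} \S 3), $f^{\ast}\theta'$ is bounded by a multiple of the Poincar\'e metric which does not depend on $f$.
So the Kobayashi pseudodistance dominates a positive multiple of the pseudodistance of $\theta'$,
and separates each point outside $Z''$ from all other points.
\end{proof}

Now put $d_0=d(3)$, and let $Z$ be the union of $Z_3$ and the boundary of ${\FGbb}$.
The boundary has dimension $\leq 1$, so $\dim (Z)\leq d_0$.
A subvariety not contained in $Z$ is of general type by Theorem \ref{thm: full} (2).
An entire curve not contained in $Z$ would lift to a Zariski dense entire curve in every model of its Zariski closure,
which contradicts Theorem \ref{thm: full} (3).
This proves Theorem \ref{thm: main}.
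\qed

\begin{remark}
For a curve $Y\not\subset Z_c$ of geometric genus $g$, Theorem \ref{thm: full} (2) says that
$2g-2\geq (1-1/c)\deg {\LL}|_{{\Yt}}$.
The coefficient cannot exceed $1$, because sub orthogonal modular curves are dense in ${\FG}$ and have $K_{{\Yt}}+\Delta\equiv{\LL}$.
\end{remark}

\begin{remark}\label{rmk: limits}
Two questions are left open.
First, when ${\G}$ is not neat, Lemma \ref{lem: log canonical} acquires an orbifold divisor,
corresponding to the reflective and elliptic obstructions of \cite{Ma2}.
We have no analogue of Proposition \ref{prop: 13} for it, and do not know whether Theorem \ref{thm: main} holds for such groups.
Second, the sections in Theorem \ref{thm: slope} live on the subvariety and need not extend to cusp forms of the same slope on ${\FG}$.
Thus for $n>d_0$ we obtain that a model of ${\FG}$ is Kobayashi hyperbolic modulo a proper algebraic subset,
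but we do not prove that this subset can be taken to be the inverse image of $Z$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, Y.-S.~Tai,
\textit{Smooth compactifications of locally symmetric varieties.} 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{BT} B.~Bakker, J.~Tsimerman,
\textit{The Kodaira dimension of complex hyperbolic manifolds with cusps.} Compos. Math. \textbf{154} (2018).

\bibitem{BDKS} I.~Balla, F.~Dr\"axler, P.~Keevash, B.~Sudakov,
\textit{Equiangular lines and spherical codes in Euclidean space.} Invent. Math. \textbf{211} (2018).

\bibitem{Bo} A.~Borel,
\textit{Introduction aux groupes arithm\'etiques.} Hermann, 1969.

\bibitem{Bou} S.~Boucksom,
\textit{On the volume of a line bundle.} Internat. J. Math. \textbf{13} (2002).

\bibitem{Br} Y.~Brunebarbe,
\textit{A strong hyperbolicity property of locally symmetric varieties.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

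\bibitem{Ca} B.~Cadorel,
\textit{Subvarieties of quotients of bounded symmetric domains.} Math. Ann. \textbf{384} (2022).

\bibitem{De} J.-P.~Demailly,
\textit{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials.}
Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997.

\bibitem{EMM} A.~Eskin, G.~Margulis, S.~Mozes,
\textit{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture.} Ann. of Math. \textbf{147} (1998).

\bibitem{Gr} D.~Grayson,
\textit{Reduction theory using semistability.} Comment. Math. Helv. \textbf{59} (1984).

\bibitem{GG} M.~Green, P.~Griffiths,
\textit{Two applications of algebraic geometry to entire holomorphic mappings.} The Chern Symposium 1979, Springer, 1980.

\bibitem{GHS} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran,
\textit{The Kodaira dimension of the moduli of $K3$ surfaces.} Invent. Math. \textbf{169} (2007).

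\bibitem{Ko} J.~Koll\'ar,
\textit{Subadditivity of the Kodaira dimension: fibers of general type.} Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem{La} S.~Lang,
\textit{Hyperbolic and Diophantine analysis.} Bull. Amer. Math. Soc. \textbf{14} (1986).

\bibitem{Laz} R.~Lazarsfeld,
\textit{Positivity in algebraic geometry I, II.} Springer, 2004.

\bibitem{Ma1} S.~Ma,
\textit{On the Kodaira dimension of orthogonal modular varieties.} Invent. Math. \textbf{212} (2018).

\bibitem{Ma2} S.~Ma,
\textit{Special holomorphic tensors on orthogonal modular varieties and applications to the Lang conjecture.} arXiv:2109.10801.

\bibitem{Me} S.~Memariansorkhabi,
\textit{Positivity of the cotangent bundle of complex hyperbolic manifolds with cusps.} arXiv:2212.10816.

\bibitem{MY} S.~Memariansorkhabi, S.-K.~Yeung,
\textit{Rational curves on toroidal compactifications of Picard modular varieties.} arXiv:2610.12071.

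\bibitem{Mu} D.~Mumford,
\textit{Hirzebruch's proportionality theorem in the non-compact case.} Invent. Math. \textbf{42} (1977).

\bibitem{Na} A.~Nadel,
\textit{The nonexistence of certain level structures on abelian varieties over complex function fields.} Ann. of Math. \textbf{129} (1989).

\bibitem{Ro} E.~Rousseau,
\textit{Hyperbolicity, automorphic forms and Siegel modular varieties.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\end{thebibliography}

\end{document}
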